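# Semidefinite programming with $\varepsilon^{-3/2}$ matrix–vector products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve a normalized semidefinite program (SDP) to accuracy $\varepsilon$ with $\tilde O(\varepsilon^{-3/2})$ matrix–vector products, with no assumption on curvature or on the rank of the solution. For scalar constraints with input size $N$, the running time is $\tilde O(N\varepsilon^{-3/2})$. The previous exponent was $5/2$. For SDPs with linear matrix inequality constraints, we prove that $3/2$ is optimal among algorithms that return an explicit solution. We also solve the Max-Cut SDP in time $\tilde O(N\varepsilon^{-3/2})$, improving on $\tilde O(N\varepsilon^{-7/2})$.

## 1. Introduction

Consider the primal–dual pair
$$\min\{\langle C,X\rangle:\ \Phi(X)\preceq B,\ X\succeq0\},\qquad \max\{-\langle B,Y\rangle:\ C+\Phi^*(Y)\succeq0,\ Y\succeq0\}.\tag{SDP}$$
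Here $C,X$ are real symmetric $n\times n$ matrices and $B,Y$ are real symmetric $m\times m$ matrices. The constraint map is $\Phi(X)=\sum_{a,b}X_{ab}U_{ab}$, where $U=[U_{ab}]$ is a symmetric $nm\times nm$ block matrix. *Scalar constraints* $\langle A_i,X\rangle\le b_i$ are the case in which $B$ and all $U_{ab}$ are diagonal. In that case $\|U\|=\max_i\|A_i\|$.

We call the problem *normalized* if the operator norms of $C,B,U$ are at most $1$, and there is an optimal pair $(X^\circ,Y^\circ)$ with common value OPT and both traces at most $1$. Trace bounds $R,r\ge1$ are handled by the usual rescaling, which replaces $\varepsilon$ by $\varepsilon/(Rr)$.

A *product* is one evaluation of $Cv$, $\Phi^*(S)v$ or $\Phi(vv^\top)$. These are the standard primitives of projection-free SDP solvers [1]. We work in exact real arithmetic, and $\tilde O$ hides powers of $\log(nm/\varepsilon)$.

### Previous results

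Conditional-gradient Lagrangian methods have error $O(1/\sqrt T)$ after $T$ eigenvector computations [1, 2]. Garber, Livney and Sabach [3] asked whether projection-free methods can do better. They obtained $O(1/T)$ under a curvature assumption, using partial SVDs whose rank is that of the solution. As they note, the assumption need not hold for linear objectives such as Max-Cut.

For general scalar constraints, the best bound we know is $\tilde O(\varepsilon^{-5/2})$ products. It was obtained by Baes, Bürgisser and Nemirovski [4], Allen-Zhu and Li [5], and Carmon, Duchi, Sidford and Tian [6]. The 2026 comparison in [7, Table 1] still lists $5/2$ as the best exponent among sparse-access solvers. For the Max-Cut SDP, the best nearly linear bound we know is $\tilde O(N\varepsilon^{-7/2})$, due to Lee and Padmanabhan [8].

Other methods make different trade-offs. Interior-point methods and methods that compute full matrix exponentials depend better on $\varepsilon$, but are superlinear in the input size. The solver of [7] can be sublinear, with exponent $9/2$.

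### New results

**Theorem 1.** A randomized algorithm solves any normalized SDP with $\tilde O(\varepsilon^{-3/2})$ products, in the following sense. It returns $\hat X\succeq0$ in factored form, of rank $\tilde O(1/\varepsilon)$, and $\hat Y\succeq0$. With probability at least $0.9$,
$$\Phi(\hat X)\preceq B+\varepsilon I,\qquad C+\Phi^*(\hat Y)\succeq-\varepsilon I,$$
and both objective values are within $\varepsilon$ of OPT. For scalar constraints the total time is $\tilde O(N\varepsilon^{-3/2})$, where $N$ is $n+m$ plus the number of nonzero input entries.

The time bound uses matrix multiplication with exponent at most $5/2$ in thin QR factorizations. Classical QR adds $\tilde O(n\varepsilon^{-2})$. For non-diagonal constraints the algorithm also computes $\tilde O(1/\varepsilon)$ exponentials of $m\times m$ matrices.

In the terms of [3], the error is $\tilde O(1/T)$ after $T$ single-vector Krylov computations, without curvature or low rank.

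**Theorem 2.** Let $C$ be symmetric, and let $N$ be $n$ plus its number of nonzero entries. In time $\tilde O(N\varepsilon^{-3/2})$ one can compute a factored $X\succeq0$ with unit diagonal that, with probability at least $0.9$, maximizes $\langle C,X\rangle$ over such matrices up to an error $\varepsilon\sum_{ij}|C_{ij}|$.

Goemans–Williamson rounding then gives a $(0.878-\varepsilon)$-approximate maximum cut in the same time. Theorem 2 does not use fast matrix multiplication.

For the lower bounds, let $\Delta_n=\{X\succeq0:\operatorname{tr}X=1\}$.

**Theorem 3.** Suppose a randomized algorithm accesses $0\preceq W\preceq9I$ through adaptive queries $v\mapsto Wv$. Suppose it outputs an explicit $X\in\Delta_n$ that, with probability at least $2/3$, minimizes $\langle W,X\rangle+\mathcal R(X)$ over $\Delta_n$ within $\varepsilon$. For small $\varepsilon$ and suitable $n=\mathrm{poly}(1/\varepsilon)$, it needs:

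- (a) $\Omega(\varepsilon^{-3/2})$ queries if $\mathcal R(X)=\|X\|$ or $\mathcal R(X)=\|X\|_F^2$;
- (b) $\Omega(\varepsilon^{-5/2})$ queries if $\mathcal R(X)=\|X\|_F$;
- (c) $\tilde\Omega(\varepsilon^{-5/4})$ queries if $\mathcal R(X)=\max_i\langle A_i,X\rangle$, for an explicit family of $O(n^2)$ matrices of norm one.

Part (a) shows that Theorem 1 is optimal up to logarithms (Section 6). Part (b) shows that for Euclidean-Lipschitz penalties, the $\tilde O(\varepsilon^{-5/2})$ products of the $1/\sqrt T$ methods cannot be improved in general. The norm in which constraints are measured therefore matters. For polynomially many scalar constraints, we leave a gap between the exponents $5/4$ and $3/2$. We prove no lower bound for Max-Cut.

### Ideas and credit

As in matrix multiplicative weights, the iterates are exponentials $X_t=e^{H_t}$. Applying one to a vector costs $\tilde O(\sqrt T)$ products. We want rate $1/T$ while using only polylogarithmically many vectors per step on average.

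We estimate differences $\Phi(X_t)-\Phi(X_{t-\ell})$ with $O(\ell)$ vectors and add them along a binary tree. The estimator adapts Hutch++ [9], and the tree is that of Woodruff, Zhang and Zhang [10]. For a general slowly moving sequence, this budget is too small.

The main new ingredient is a primal–dual iteration with long memory. It keeps $\sum_{s<t}\|X_s^{1/2}-X_t^{1/2}\|_F^2/(t-s)^2$ polylogarithmic, and this one quantity pays for the estimation errors at every scale. It is a multiscale version of anchored variance reduction for games [11, 12].

For Max-Cut we use the entropic dual, as in [13], and variance reduction, as in [8]. The lower bounds use the Wishart conditioning method of [14] with a new determinant potential. A related lower bound for PCA appears in [15].

## 2. Standard tools

We write $|v|$ for the Euclidean norm and $\|\cdot\|_1$ for the trace norm. The letter $c$ denotes absolute constants. Since $\Phi(vw^\top)=(v\otimes I)^\top U(w\otimes I)$, we have $\|\Phi(X)\|\le\|X\|_1$ and $\|\Phi^*(Y)\|\le\|Y\|_1$.

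For positive semidefinite $a,b$, put
$$V(a,b)=\operatorname{tr}(a\log a-a\log b-a+b),\qquad\delta(a,b)=\|a^{1/2}-b^{1/2}\|_F.$$
Then
$$\delta^2\le V,\qquad\|a-b\|_1\le\delta\,(\sqrt{\operatorname{tr}a}+\sqrt{\operatorname{tr}b}),\qquad\operatorname{tr}a\le2\operatorname{tr}b+2\delta^2,\tag1$$
$$\langle\log a-\log b,\,a-u\rangle=V(a,b)+V(u,a)-V(u,b).\tag2$$
The first inequality follows from its scalar version by expanding in eigenbases of $a$ and $b$. The functions $H\mapsto\operatorname{tr}e^H$ and $H\mapsto V(u,e^H)$ are convex.

We use four published results.

**(A)** [16, Theorem 4.1] Let $\Lambda\ge1$, $\rho\ge2$ and $\zeta\le1$. On an interval of length $\Lambda$ with right endpoint $\log\rho$, an explicit polynomial of degree $O(\sqrt\Lambda\log(\rho/\zeta))$ approximates $e^{x/2}$ within $\zeta$.

**(B)** [17, Theorem 10.6] Let $E$ be $n\times n$, and let $\Omega$ be $n\times4k$ standard Gaussian with $4k\le n$. If $P$ projects onto the range of $E\Omega$, then $\mathbb E\|(I-P)E\|\le c\|E\|_F/\sqrt k$.

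**(C)** [18] For independent centered $m\times m$ matrices $S_l$,
$$\mathbb E\Big\|\sum S_l\Big\|^2\le c\log^2(2m)\Big(\Big\|\sum\mathbb ES_lS_l^\top\Big\|+\Big\|\sum\mathbb ES_l^\top S_l\Big\|+\mathbb E\max_l\|S_l\|^2\Big).$$

**(D)** For $m\times m$ martingale differences $D_s$,
$$\mathbb E\max_v\Big\|\sum_{s\le v}D_s\Big\|^2\le c\log(2m)\sum_s\mathbb E\|D_s\|^2.$$
This follows from 2-uniform smoothness of Schatten norms [19] and Doob's inequality.

## 3. Sketching a difference

For symmetric $M,M'$ and an integer $k\ge1$, define a random matrix $Z$ as follows. If $16k\ge n$, let $Z=I$. Otherwise draw independent standard Gaussian matrices $\Omega\in\mathbb R^{n\times8k}$ and $G\in\mathbb R^{n\times k}$. Let $Q$ have $16k$ orthonormal columns whose span contains the columns of $M\Omega$ and $M'\Omega$. Put $P=I-QQ^\top$ and $Z=[Q,\ PG/\sqrt k]$. Define
$$\operatorname{Sk}(M,M',k)=\Phi(MZZ^\top M)-\Phi(M'ZZ^\top M').$$
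This takes $O(k)$ products and $O(k)$ applications of $M$ and $M'$ to vectors.

**Lemma 4.** The error $\xi=\operatorname{Sk}(M,M',k)-\Phi(M^2-M'^2)$ has mean zero, and
$$\mathbb E\|\xi\|^2\le c\log^2(2m)\log^2(2k)\,\frac{\|M-M'\|_F^2\,\|M+M'\|_F^2}{k^2}.$$

*Proof.* Assume $16k<n$. Put $E=M-M'$, $F=M+M'$ and $\Xi=ZZ^\top-I=P(GG^\top/k-I)P$. Then $\xi$ is the symmetric part of $\Phi(E\Xi F)$, so it is centered.

The two halves of $\Omega$ give two independent upper bounds on $\|PE\|$. Multiplying them and using (B) gives $\mathbb E\|PE\|^2\le c\|E\|_F^2/k$. The same holds for $F$.

Condition on $Q$, and let $\tilde U=(PE\otimes I)U(FP\otimes I)$. Then $\Phi(E\Xi F)$ is the average of $k$ independent copies of
$$S=\sum_{a,b}(g_ag_b-\mathbf 1_{a=b})\tilde U_{ab},\qquad g\sim\mathcal N(0,I).$$
The Gaussian fourth-moment formula gives
$$\mathbb ESS^\top=\sum_{a,b}(\tilde U_{ab}\tilde U_{ab}^\top+\tilde U_{ab}\tilde U_{ba}^\top)\preceq2\sum_a(\tilde U\tilde U^\top)_{aa}\preceq2\|PF\|^2\|E\|_F^2\,I.$$
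The last step uses $\tilde U\tilde U^\top\preceq\|PF\|^2(PE^2P\otimes I)$. Likewise $\mathbb ES^\top S\preceq2\|PE\|^2\|F\|_F^2I$.

Finally, $\|S\|\le|EPg|\,|FPg|+\|E\|_F\|F\|_F$. Gaussian concentration gives $\mathbb E\max_{l\le k}\|S_l\|^2\le c\log^2(2k)\|E\|_F^2\|F\|_F^2$. Apply (C) and average over $Q$. ∎

## 4. Proof of Theorem 1

### 4.1 The algorithm

Write $z=X\oplus Y$ for a block-diagonal pair, and let
$$g(z)=(C+\Phi^*(Y))\oplus(B-\Phi(X)).$$
The bilinear form $\omega(z,z')=\langle g(z)-g(0),z'\rangle$ is antisymmetric, and $|\omega(z,z')|\le\|z\|_1\|z'\|_1$.

Fix $T=2^J\ge64$ and set
$$L=\log_2(nmT),\quad K=2J,\quad\theta=\frac{2(J+4)}T\le\frac12,\quad\rho=c_1L^2,\quad\eta=L^{-c_0},\quad\mu=\frac\theta\eta.$$
The absolute constants $c_1$ and then $c_0$ are chosen large enough. We write $a\lesssim b$ if $a\le L^cb$ with $c$ **independent of $c_0$**. Thus multiplication by $\eta$ absorbs any factor hidden in $\lesssim$.

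The memory weights are $w_\ell=\sum_{j\ge0:\,2^j\ge\ell}2^{-2j-1}$ for $\ell\ge1$. They form the mixture, with weights $2^{-j-1}$, of the uniform distributions on $\{1,\dots,2^j\}$. Hence
$$\sum_\ell w_\ell=1,\qquad w_\ell\ge\frac1{8\ell^2},\qquad\sum_\ell w_\ell\min(\ell,T)\le\frac J2+1.\tag3$$

Let $p$ approximate $e^{x/2}$ within $T^{-2}/\sqrt n$ on $[-\log n-KT,\ \log\rho]$. To each iterate $z=X\oplus Y$ attach $M=p(\log X)$, with the same indices. Let $\ell_t$ be the largest power of two dividing $t$.

Start with $z^0=(I/n)\oplus(I/m)$ and $\varphi^0=\operatorname{Sk}(M^0,0,T)$. Epoch $r=0,\dots,K-1$ runs as follows.

1. Set $z_t=z^r$ for all $t\le0$, and $\varphi_0=\varphi^r$.
2. For $t=1,\dots,T$, set
$$\log z_t=\theta\log z^0+(1-\theta)\sum_{\ell\ge1}w_\ell\log z_{t-\ell}-\eta\big[(C+\Phi^*(Y_{t-1}))\oplus(B-\varphi_{t-1})\big].\tag4$$
If $t<T$, also set $\varphi_t=\varphi_{t-\ell_t}+\operatorname{Sk}(M_t,M_{t-\ell_t},\ell_t)$.
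3. Set $\log z^{r+1}=\frac1T\sum_{t=1}^T\log z_t$ and $\varphi^{r+1}=\varphi^r+\operatorname{Sk}(M^{r+1},M^r,T)$.

Return $\hat Y=Y^K$ and $\hat X=M^KZZ^\top M^K$, with $Z$ from a fresh call to $\operatorname{Sk}(M^K,0,T)$.

**Cost.** The matrix $X_t$ is never formed. Its logarithm has the form $-(\log n)I-\gamma_tC-\Phi^*(S_t)$, and we store the scalar $\gamma_t$ and the matrix $S_t$. By (A), applying $M_t$ to a vector costs $\tilde O(\sqrt T)$ products. Since $\sum_{t<T}\ell_t=JT/2$, the total is $\tilde O(T^{3/2})$ products.

The weights $w_\ell$ are constant on dyadic ranges, so (4) is a combination of $O(J)$ prefix sums. For scalar constraints all $m\times m$ matrices are diagonal, and a product takes time $O(N)$. A sketch with parameter $k$ needs a further $O(nk^{3/2})$ operations using fast QR [20], or $O(nk^2)$ classically. These bounds give the stated costs once we show that $T=\tilde O(1/\varepsilon)$ suffices.

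### 4.2 The sketching errors

For the analysis, stop the run at the first iterate whose trace exceeds $\rho$, before sketching it. Let $z^R$ be the last restart point produced, so $R=K$ if the run is not stopped. By convexity, restart points have trace at most $\rho$.

Before the stop, the gradient term in (4) changes $\log X$ by at most $\eta(1+\rho)\le1$ in norm. So every sketched iterate lies in the range where $p$ is accurate, and $\|M-X^{1/2}\|_F\le T^{-2}$.

Put $e^r=\varphi^r-\Phi((M^r)^2)$. Within an epoch, let $\zeta_s$ be $\ell_s$ times the error of the sketch at step $s$, and put
$$d_s=\delta(z_s,z_{s-\ell_s})+T^{-2},\qquad\sigma_v^2=\sum_{s\le v}d_s^2.$$
Telescoping along the binary expansion of $t$ gives
$$\varphi_t-\Phi(X_t)=e^r+\sum_{s:\ s\le t<s+\ell_s}\frac{\zeta_s}{\ell_s}+\Phi(M_t^2-X_t).\tag5$$
The sum has at most $J$ terms, and the last term has norm $\lesssim T^{-2}$.

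**Lemma 5.** With probability at least $0.95$,
$$\|e^0\|\lesssim\frac1T,\qquad\|e^{r+1}-e^r\|\lesssim\frac{\delta(z^{r+1},z^r)+T^{-2}}T\quad(r<R),\tag6$$
and for every sketched step $v$ of every epoch,
$$\sum_{s\le v}\|\zeta_s\|^2\lesssim\sigma_v^2,\qquad\Big\|\sum_{s\le v}\zeta_s\Big\|\lesssim\sigma_v,\qquad\Big|\sum_{s\le v}\langle\zeta_s,Y_s-Y_0\rangle\Big|\lesssim\sigma_v^2.\tag7$$

*Proof.* Lemma 4 and Markov's inequality give each bound in (6) with failure probability at most $1/(200K)$.

For (7), note that $d_s,\sigma_s,Y_s$ are determined before sketch $s$ is drawn. Given the past, $\zeta_s$ is centered and has second moment $\lesssim d_s^2$. Since $T^{-2}\le d_s\lesssim1$,
$$\sum_{s\le v}d_s^2/\sigma_s^2\le1+\log(\sigma_v^2/\sigma_1^2)\lesssim1.$$
Following the binary expansion of $s$ and using (1) gives $\|Y_s-Y_0\|_1\lesssim\sigma_s$. Using (D) for the last two, each of
$$\sum_s\frac{\|\zeta_s\|^2}{\sigma_s^2},\qquad\max_v\Big\|\sum_{s\le v}\frac{\zeta_s}{\sigma_s}\Big\|^2,\qquad\max_v\Big|\sum_{s\le v}\frac{\langle\zeta_s,Y_s-Y_0\rangle}{\sigma_s^2}\Big|^2$$
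has expectation $\lesssim1$. So each is $\lesssim1$ except with probability $1/(200K)$. Since $\sigma_s$ increases, summation by parts gives (7). A union bound finishes the proof. ∎

Until the final sketch, the argument is now deterministic on this event.

### 4.3 The comparator

Put $e=e^R$. By (6), $\|e\|\lesssim1/T$, so $\|e\|\le\mu/4$. We compare the iterates with a point $u=X_u\oplus Y_u\succ0$ satisfying
$$\mu(\log u-\log z^0)=-g(u)+(0\oplus e).\tag8$$
To construct it, let $X_u$ minimize
$$\langle C,X\rangle+\mu V(X,I/n)+\tfrac\mu m\operatorname{tr}e^{(\Phi(X)+e-B)/\mu}$$
over $X\succeq0$, and let $Y_u=\frac1me^{(\Phi(X_u)+e-B)/\mu}$. The entropy term ensures that the minimizer exists and is positive definite. Stationarity gives (8). The point $u$ depends on the whole run, which is harmless because Lemma 5 does not involve it.

Let $z^\circ=X^\circ\oplus Y^\circ$. Optimality gives $g(z^\circ)\succeq0$ and $\langle g(z^\circ),z^\circ\rangle=0$. By antisymmetry, $\langle g(u),u-z^\circ\rangle=\langle g(z^\circ),u\rangle\ge0$. Pair (8) with $u-z^\circ$ and use (2):
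$$V(u,z^0)\le V(z^\circ,z^0)+\tfrac14(\operatorname{tr}u+1).$$
We have $V(z^\circ,z^0)\le\log(nm)+2$, and $\operatorname{tr}u\le4+2V(u,z^0)$ by (1). Therefore
$$V(u,z^0)+\operatorname{tr}u=O(L),\tag9$$
with a constant independent of $c_0$ and $c_1$.

Define the nonincreasing sequence
$$P_r=T^{-2}+\max_{r\le r'\le R}V(u,z^{r'}).$$
By (6) and the triangle inequality for $\delta$,
$$\|e^r-e\|\lesssim\sqrt{P_r}/T.\tag{10}$$

### 4.4 One epoch

Fix an epoch $r$ and a step $\tau$ that it reaches. Put
$$\mathcal E[a,b]=\sum_{a\le s<t\le b}\frac{\delta(z_s,z_t)^2}{(t-s)^2},\qquad\mathcal E=\mathcal E[0,\tau].$$
For $1\le s\le\min(\tau,T-1)$, let $D_s$ be the $\delta$-diameter of $\{z_t:|t-s|\le\ell_s,\ t\le\tau\}$.

**Lemma 6.** For $0\le a<b\le\tau$, we have $\delta(z_a,z_b)^2\lesssim\mathcal E[a,b]$. Moreover $\sum_sD_s^2\lesssim\mathcal E$.

*Proof.* Let $A\subseteq A'\subseteq[a,b]$ be integer intervals with $|A'|\le2|A|$. By Jensen's inequality, the squared Frobenius distance between the means of $z_t^{1/2}$ over $A$ and over $A'$ is at most
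$$\frac1{|A||A'|}\sum_{s\in A,\,t\in A'}\delta(z_s,z_t)^2\le4\mathcal E[a,b].$$
Here we used $(t-s)^2\le2|A||A'|$. Each of $\{a\}$ and $\{b\}$ is joined to $[a,b]$ by at most $J+1$ such enlargements. This proves the first claim.

For a fixed value of $\ell_s$, the intervals $[s-\ell_s,s+\ell_s]$ share only endpoints. There are $J$ such values, so the second claim follows. ∎

**Lemma 7.** Suppose $\operatorname{tr}z_\tau\le3\rho$, and put $v_t=V(u,z_t)$. Then
$$v_\tau+\theta\sum_{t=1}^\tau v_t+\frac{\mathcal E}{16}\le(J+4)P_r.$$

*Proof.* Let $a(s,t)=\omega(z_s-u,z_t-u)$. Eliminate $\log z^0$ between (4) and (8), pair with $z_t-u$, and use (2). This gives
$$\begin{aligned}&v_t-(1-\theta)\sum_\ell w_\ell v_{t-\ell}+(1-\theta)\sum_\ell w_\ell V(z_t,z_{t-\ell})+\theta V(z_t,u)\\&\qquad=-\eta\,a(t-1,t)+\eta\langle\varphi_{t-1}-\Phi(X_{t-1})-e,\ Y_t-Y_u\rangle.\end{aligned}$$
Sum over $1\le t\le\tau$ and use (1), (3) and (5):
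$$\frac{v_\tau}2+\theta\sum_{t=1}^\tau v_t+\frac{\mathcal E}{16}\le\Big(\frac J2+1\Big)v_0+\eta(\mathrm{Lag}+\mathrm{Drift}+\mathrm{Noise}+\mathrm{Bias}).\tag{11}$$
Here $\mathrm{Lag}=-\sum_ta(t-1,t)$. The other three terms come from $e^r-e$, the sum in (5), and the last term of (5), respectively.

Put $\Delta^2=\mathcal E+P_r$. All traces are $\lesssim1$, so trace-norm distances are $\lesssim\delta$-distances. Lemma 6 gives $\|z_t-u\|_1\lesssim\Delta$ for $t\le\tau$, and $\sigma_{\tau-1}\lesssim\Delta$.

*Lag.* Antisymmetry gives
$$a(i,s)+a(s,j)=a(i,j)+\omega(z_s-z_i,\,z_j-z_s).$$
For this calculation set $z_t=z_\tau$ for $t>\tau$. Bisecting $[0,T]$ repeatedly yields
$$-\mathrm{Lag}=a(0,\tau)+\sum_{s<\tau}\omega(z_s-z_{s-\ell_s},\ z_{s+\ell_s}-z_s).$$
Hence $|\mathrm{Lag}|\lesssim\Delta^2+\sum_sD_s^2\lesssim\Delta^2$.

*Noise.* We have
$$\mathrm{Noise}=\sum_{s<\tau}\frac1{\ell_s}\sum_{s<t\le\min(s+\ell_s,\tau)}\langle\zeta_s,Y_t-Y_u\rangle.$$
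Replacing $Y_t$ by $Y_s$ changes this by $\lesssim\sum_s\|\zeta_s\|D_s\lesssim\Delta^2$, by Cauchy–Schwarz, (7) and Lemma 6. At most $J$ inner sums have fewer than $\ell_s$ terms, and completing them costs $\lesssim\Delta^2$. What remains is
$$\sum_{s<\tau}\langle\zeta_s,Y_s-Y_0\rangle+\Big\langle\sum_{s<\tau}\zeta_s,\ Y_0-Y_u\Big\rangle,$$
which is $\lesssim\Delta^2$ by (7).

*Bias.* This is $\lesssim T\cdot T^{-2}\Delta\le\Delta^2$.

For large $c_0$, these three terms contribute at most $\mathcal E/32+P_r/2$ to (11).

*Drift.* By (10), $\mathrm{Drift}\lesssim T^{-1}\sum_t\sqrt{P_rv_t}$. Since $\theta\ge1/T$, for large $c_0$ we get $\eta\,\mathrm{Drift}\le\frac\theta2\sum_tv_t+P_r/2$.

Insert these bounds and $v_0\le P_r$ in (11), and multiply by two. ∎

### 4.5 Conclusion

For $r<R$, Lemma 7 with $\tau=T$ and convexity give
$$V(u,z^{r+1})\le\frac1T\sum_tv_t\le\frac{P_r}2.$$
Since $P_r$ is nonincreasing, $P_{r+1}\le P_r/2+T^{-2}$. Either $P_0=V(u,z^0)+T^{-2}$, or $P_0=P_1$ and hence $P_0\le2T^{-2}$. By (9),
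$$P_0=O(L),\qquad P_r\le2^{-r}P_0+2T^{-2}.\tag{12}$$

**The run is never stopped.** Suppose it stops at step $\tau$ of epoch $R$. Lemmas 7 and 6, applied at step $\tau-1$, give $\sigma_{\tau-1}\lesssim1$. (This is trivial if $\tau=1$.) Then (5)–(7) give $\|\varphi_{\tau-1}\|\lesssim1$. So the last term of (4) has norm at most $1$, and convexity of $\operatorname{tr}\exp$ gives $\operatorname{tr}z_\tau\le3\rho$.

Lemma 7 now applies at step $\tau$. With (1), (9) and (12), it gives
$$\operatorname{tr}z_\tau\le2\operatorname{tr}u+2v_\tau=O(L^2).$$
The constant does not depend on $c_1$. For large $c_1$ this contradicts $\operatorname{tr}z_\tau>\rho$.

**Accuracy.** We now have $R=K$, and (12) gives $\|z^K-u\|_1\lesssim1/T$. Apply Lemma 4 to the final sketch, once for $\Phi$ and once for $\langle C,\cdot\rangle$. Except with probability $0.05$,
$$\|\Phi(\hat X-X_u)\|+|\langle C,\hat X-X_u\rangle|+\|\hat Y-Y_u\|_1\lesssim1/T.$$
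By (8) and (9), $g(u)\succeq-O(\mu L)I$. They also give
$$|\langle C,X_u\rangle+\langle B,Y_u\rangle|=|\langle g(u),u\rangle|\le\|e\|\operatorname{tr}u+\mu\,|V(u,z^0)+\operatorname{tr}u-2|=O(\mu L).$$
Thus $\hat X$ and $\hat Y$ are feasible within $\varepsilon'=L^{O(1)}/T$, and their objective values differ by at most $\varepsilon'$.

Pairing the constraints with $Y^\circ$ and $X^\circ$ gives $\langle C,\hat X\rangle\ge\mathrm{OPT}-\varepsilon'$ and $-\langle B,\hat Y\rangle\le\mathrm{OPT}+\varepsilon'$. So both values are within $2\varepsilon'$ of OPT. Taking $T=\tilde O(1/\varepsilon)$ proves Theorem 1. ∎

## 5. Max-Cut: proof of Theorem 2

Theorem 1 does not apply directly, because the $n$ diagonal constraints need relative accuracy. We use a similar tree of differences inside a dual descent method. Notation is local to this section.

Scale $C$ so that $\sum|C_{ij}|=1/2$. Put
$$d_i=\sum_j|C_{ij}|+\frac1{2n},\qquad b_i=\sqrt{d_i},\qquad A_{ij}=\frac{C_{ij}}{b_ib_j}.$$
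Then $\sum d_i=1$, and the problem is to maximize $\langle A,X\rangle$ over $X\succeq0$ with $\operatorname{diag}X=d$. Let $\bar A$ be the entrywise absolute value of $A$. Since $\bar Ab\le b$, Schur's test gives $\|A\|\le\|\bar A\|\le1$.

Let $\beta=c\log(2n)/\varepsilon\ge\log(8n)$, and define
$$H=\beta A+\operatorname{Diag}(y),\qquad x=\operatorname{diag}e^H,\qquad f(y)=\operatorname{tr}e^H-\langle d,y\rangle.$$
The function $f$ is convex, with gradient $r=x-d$. It has a minimizer $y^*$, because $x_i\ge e^{H_{ii}}\ge e^{y_i-\beta}$.

Let $\kappa_i(t)$ be $t/d_i$ clipped to $[-1,1]$. Put
$$\psi_i(t)=t\kappa_i(t)=\min(t^2/d_i,|t|),\qquad\psi(r)=\sum_i\psi_i(r_i),\qquad\chi=\psi(x-d).$$
We use the following elementary inequalities, where $a_i=\sqrt{x_i}$:
$$|t\kappa_i(t')|\le\psi_i(t)+\psi_i(t'),\qquad\psi\Big(\sum_{j=1}^kr^{(j)}\Big)\le k^2\sum_j\psi(r^{(j)}),\tag{13}$$
$$t\kappa_i(t+t')\ge\tfrac12\psi_i(t)-8\psi_i(t'),\tag{14}$$
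$$(a_i-b_i)^2\le\frac{r_i^2}{x_i+d_i}\le\psi_i(r_i)\le6(a_i-b_i)^2.\tag{15}$$
For (13), compare with the largest argument. For (14), separate $|t'|\le|t|/2$ from its complement. For the last part of (15), separate $x_i\le2d_i$ from its complement. That split also gives $\operatorname{tr}e^H\le2+\chi$.

### 5.1 The dual is well conditioned

Let $h_j=|a_j-b_j|$. We claim that
$$y_i\ge5\beta\ \Rightarrow\ x_i>d_i,\qquad\qquad y_i\le-5\beta\ \Rightarrow\ a_i\le\tfrac34b_i+\tfrac14(\bar Ah)_i.\tag{16}$$
The first implication follows from $x_i\ge e^{y_i-\beta}$.

For the second, an eigenpair $(\lambda,v)$ of $H$ satisfies $(\lambda-y_i)v_i=\beta(Av)_i$. If $\lambda\ge-\beta$, then $|v_i|\le\frac14\sum_j\bar A_{ij}|v_j|$. Multiply by $e^{\lambda/2}$ and take the Euclidean norm over these eigenpairs. By Minkowski's inequality, they contribute at most $\frac14(\bar Aa)_i\le\frac14b_i+\frac14(\bar Ah)_i$ to $a_i$. The other eigenpairs contribute at most $e^{-\beta/2}\le b_i/2$. This proves (16).

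At $y^*$ we have $x=d$, so (16) gives $\|y^*\|_\infty<5\beta$.

**Lemma 8.** If $\|y\|_\infty\le6\beta$, then $f(y)-f(y^*)\le16\beta\chi$.

*Proof.* Put $w=y-y^*$. Let $(\lambda,v)$ and $(\lambda',v')$ range over orthonormal eigenbases of $H$ and $H^*$. Since $v^\top\operatorname{Diag}(w)v'=(\lambda-\lambda')\langle v,v'\rangle$,
$$\begin{aligned}\langle r,w\rangle&=\sum\langle v,v'\rangle^2(e^\lambda-e^{\lambda'})(\lambda-\lambda'),\\ \sum_i(x_i+d_i)w_i^2&=\sum\langle v,v'\rangle^2(e^\lambda+e^{\lambda'})(\lambda-\lambda')^2.\end{aligned}$$
We have $\tanh(t/2)\ge t/(2+t)$ for $t\ge0$, and $|\lambda-\lambda'|\le14\beta$. So the second sum is at most $16\beta\langle r,w\rangle$. Cauchy–Schwarz and (15) give $\langle r,w\rangle^2\le16\beta\chi\langle r,w\rangle$. Convexity gives $f(y)-f(y^*)\le\langle r,w\rangle$. ∎

### 5.2 The iteration

Given an estimate $\varphi_t$ of $x_t$, let $q_t=\kappa(\varphi_t-d)$ and $y_{t+1}=y_t-\alpha q_t$, where $\alpha\le1/144$. A coordinate that would leave $[-6\beta,6\beta]$ is *frozen*: we set that entry of $q_t$ to zero. Put $E_t=\psi(\varphi_t-x_t)$ and $M_t=e^{H_t/2}$.

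**Lemma 9.** We have $f(y_{t+1})\le f(y_t)-\alpha\chi_t/4+9\alpha E_t$. For $s<t$,
$$\|M_s-M_t\|_F^2\le\alpha\sum_{s\le l<t}(\chi_s+\chi_t+8\chi_l+8E_l).\tag{17}$$

*Proof.* Drop the time index. By (16), a frozen coordinate either has $|r_i|\le|\varphi_i-x_i|$, or has $y_i\le-5\beta$ and $r_i>0$. By (15) and (16), coordinates of the second kind contribute at most $\frac6{16}|\bar Ah|^2\le\frac38\chi$ to $\chi$.

Applying (14) to the unfrozen coordinates therefore gives $\langle r,q\rangle\ge\frac5{16}\chi-8E$. Also, by (13),
$$\sum_ix_iq_i^2\le\sum_i(d_iq_i^2+|r_iq_i|)\le9\chi+8E.$$
The Golden–Thompson inequality gives
$$f(y-\alpha q)\le f(y)-\alpha\langle r,q\rangle+\alpha^2\sum_ix_iq_i^2.$$
This proves the first claim.

By (1), the left side of (17) is at most the symmetrized relative entropy of $e^{H_s}$ and $e^{H_t}$. That equals $\langle r_s-r_t,y_s-y_t\rangle=\alpha\sum_l\langle r_s-r_t,q_l\rangle$. Now apply (13). ∎

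### 5.3 The estimates

For two iterates, estimate $x-x'$ by
$$\operatorname{diag}(MGG^\top M-M'GG^\top M')/k,$$
with a fresh $n\times k$ Gaussian $G$. Let $\xi$ be the error, and let $\nu_i$ be the norm of row $i$ of $(M-M')/\sqrt k$. Then $\xi_i$ is centered, with variance at most $2\nu_i^2(a_i+a_i')^2$.

If $h_i+h_i'\le b_i$, use $\psi_i(t)\le t^2/d_i$. Otherwise use $\psi_i(t)\le|t|$. In both cases $\mathbb E\psi_i(\xi_i)\le c(\nu_i^2+\nu_i(h_i+h_i'))$. Summing and using (15),
$$\mathbb E\psi(\xi)\le c\Big(\frac{\|M-M'\|_F^2}{k\sqrt\alpha}+\sqrt\alpha\,(\chi+\chi')\Big).\tag{18}$$
With $M'=0$ we estimate $x$ itself, and the variances are $2x_i^2/k$. Splitting at $x_i=2d_i$ gives
$$\mathbb E\psi(\xi)\le c(1/k+\chi/\sqrt k).\tag{19}$$

An epoch has steps $0\le t<T=2^J$. At step $t$ it maintains anchors $\pi_0,\dots,\pi_J$, defined as follows.

- The first anchor is $\pi_0=t$.
- For $j\ge1$, the anchor $\pi_j$ starts at $0$. Whenever $t$ is a positive multiple of $2^j$, it is redrawn uniformly from $[t-2^j,t)$. In particular $\pi_J=0$ throughout.

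Estimate $x_0$ once, with $k=T$. For $j<J$, estimate $x_{\pi_j}-x_{\pi_{j+1}}$ afresh, with $k=2^j$, whenever $2^j$ divides $t$. Let $\varphi_t$ be the sum of the $J+1$ current estimates. An epoch uses $O(JT)$ Gaussian vectors.

Take $\alpha=c'J^{-6}$ with $c'$ a small absolute constant. Choose $T=\tilde O(\beta)$ with $T\ge c\beta/\alpha$ for a large constant $c$.

We apply each $M_t$ through (A), with Frobenius error at most $T^{-3}$ whenever $\chi_t\le T^2$. In that case the spectrum of $H_t$ lies in $[-7\beta,\log(T^2+2)]$, so degree $\tilde O(\sqrt\beta)$ suffices. The approximation changes each estimate by $O(1/T)$ in expected $\ell_1$ norm. By (13), it adds $O(1/T)$ to (18) and (19), up to constants. For the analysis, use the exact $M_t$ whenever $\chi_t>T^2$. We check below that this case is unlikely to occur.

Condition on the start of an epoch. Let $\bar\chi$ and $\bar E$ be the averages of $\mathbb E\chi_t$ and $\mathbb EE_t$ over the epoch. They are finite because $y_t$ stays in a box.

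Since anchors are drawn uniformly, the time average of $\mathbb E\chi_{\pi_j}$ is at most $\bar\chi+\chi_0$. Both $\pi_j$ and $\pi_{j+1}$ lie in $(t-2^{j+2},t]$. So by (17), the time average of $2^{-j}\mathbb E\|M_{\pi_j}-M_{\pi_{j+1}}\|_F^2$ is at most $c\alpha(\bar\chi+\bar E+\chi_0)$. Now (13), (18) and (19) give
$$\bar E\le cJ^3\big(\sqrt\alpha\,(\bar\chi+\bar E+\chi_0)+1/T\big).$$
Summing the descent inequality of Lemma 9 and using Lemma 8 gives
$$\bar\chi/4\le9\bar E+16\beta\chi_0/(\alpha T).$$
With our choice of $\alpha$ and $T$, these imply
$$\bar\chi\le\chi_0/2+cJ^3/T.$$

Start at $y=-(\beta+\log n)\mathbf 1$, where $\chi\le2$. Run $J$ epochs, starting each later epoch at a uniformly random iterate of the previous one. A uniformly random iterate of the last epoch has $\mathbb E\chi\le cJ^3/T\le1/(100\beta)$.

The sum of all $\mathbb E\chi_t$ over the run is $O(JT)$. So some $\chi_t$ exceeds $T^2$ with probability only $O(J/T)$. The total time is $\tilde O(NT\sqrt\beta)=\tilde O(N\varepsilon^{-3/2})$.

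### 5.4 Rounding

With probability at least $0.98$, we now have a point $y$ with $\chi\le1/\beta$. Then $\operatorname{tr}e^H\le3$, so $S=(2I-H)/\beta$ satisfies $0\preceq S\preceq9I$. Splitting the spectrum of $H$ at $-\log(2n)$ gives $\langle S,e^H\rangle\le c\log(2n)/\beta$.

The matrix $A+S$ is diagonal, so $\langle A+S,X\rangle$ is constant on the feasible set. Hence every feasible $X$ has suboptimality at most $\langle S,X\rangle$.

Let $F=MG/\sqrt T$, with a fresh $n\times T$ Gaussian $G$. Compute it through the polynomial approximation, and rescale row $i$ to length $b_i$. Call the result $F'$. Then $F'F'^\top$ is feasible.

The length of row $i$ of $F$ differs from $a_i$ by at most $2x_i/T$ in mean square. With (15), this gives $\mathbb E\|F'-F\|_F^2\le c(\chi+1/T)$. Therefore
$$\mathbb E\langle S,F'F'^\top\rangle\le2\langle S,e^H\rangle+18\,\mathbb E\|F'-F\|_F^2\le c\log(2n)/\beta.$$
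Markov's inequality and the choice of $\beta$ prove Theorem 2. ∎

## 6. Lower bounds

Let $W=\Gamma^\top\Gamma$, where $\Gamma$ is $(n+1)\times n$ with independent $\mathcal N(0,1/n)$ entries. Then $\|W\|\le9$ with probability tending to one. We may assume that the queries $v_1,v_2,\dots$ are orthonormal.

**Lemma 10.** Let $Q=[v_1,\dots,v_q]$ be chosen adaptively, with $q\le n/2$. For every $\gamma>0$,
$$\mathbb E\log\det\big(I+\gamma(Q^\top WQ)^{-1}\big)\le q\sqrt{2\gamma}.$$

*Proof.* Let $\mathcal V_i=\operatorname{span}(v_1,\dots,v_i)$, and let $P_i$ project onto $\mathcal V_i^\perp$. Cholesky elimination along the queries writes $W=\sum_{j\le i}y_jy_j^\top+W_i$. Here $y_i=a_iv_i+g_i$ with $g_i\in\mathcal V_i^\perp$, and $W_i$ is supported on $\mathcal V_i^\perp$. The first $i$ answers carry the same information as $y_1,\dots,y_i$.

Rotation invariance and the Bartlett decomposition give the following by induction, as in [14]. Given the past, $a_i$, $g_i$ and $W_i$ are independent, with
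$$na_i^2\sim\chi^2_{n-i+2},\qquad g_i\sim\mathcal N(0,P_i/n).$$
Also, $nW_i$ is standard Wishart on $\mathcal V_i^\perp$ with $n-i+1$ degrees of freedom. With $s_i=(n-i)/n\ge1/2$, we get $\mathbb E|g_i|^2=s_i$ and $\mathbb Ea_i^{-2}=1/s_i$.

Define a positive semidefinite form $B_i$ on $\mathcal V_i^\perp$ by
$$z^\top B_iz=\min_{w\in\mathcal V_i}\Big(\gamma|w|^2+\sum_{j\le i}\langle y_j,z+w\rangle^2\Big),\qquad B_0=0.$$
Put $x_i=\gamma+v_i^\top B_{i-1}v_i$ and $p_i=P_iB_{i-1}v_i$. Minimizing over the $v_i$-component of $w$ last gives
$$B_i=P_iB_{i-1}P_i+g_ig_i^\top-\frac{(p_i+a_ig_i)(p_i+a_ig_i)^\top}{x_i+a_i^2}.$$
Take traces and condition on the past. Average first over $g_i$, and then apply Jensen's inequality in the variable $a_i^{-2}$:
$$\mathbb E[\operatorname{tr}B_i-\operatorname{tr}B_{i-1}]\le\gamma-x_i+s_i\,\mathbb E\frac{x_i}{x_i+a_i^2}\le\gamma-\frac{x_i^2}{s_i+x_i}.$$
Since $\operatorname{tr}B_q\ge0$, it follows that $\mathbb E\sum_ix_i^2/(s_i+x_i)\le q\gamma$.

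The $i$th Cholesky pivots of $Q^\top WQ$ and $Q^\top WQ+\gamma I$ are $a_i^2$ and $a_i^2+x_i$. So the log-determinant in the lemma equals $\sum_i\log(1+x_i/a_i^2)$. By Jensen's inequality, $\log(1+t)\le t/\sqrt{1+t}$, and Cauchy–Schwarz, its mean is at most
$$\mathbb E\sum_i\log(1+x_i/s_i)\le\sqrt2\,\mathbb E\sum_i\frac{x_i}{\sqrt{s_i+x_i}}\le q\sqrt{2\gamma}.\qquad∎$$

**Lemma 11.** Let $k\le n/4$ be a positive integer. Suppose an algorithm makes $q$ queries and, with probability at least $1/2$, outputs $X\in\Delta_n$ with $\langle W,X\rangle\le\gamma/4$ and $\|X\|_F^2\le1/(4k)$. Then
$$q\ge\min\{n/4,\ k/(9\sqrt\gamma)-k\}.$$

*Proof.* Assume $q\le n/4$. On success, the eigenvalues of $X$ above $1/(2k)$ sum to at most $1/2$. Remove them and renormalize. This gives $X'\in\Delta_n$ with $\|X'\|\le1/k$ and $\langle W,X'\rangle\le\gamma/2$.

The matrix $kX'$ is a convex combination of rank-$k$ orthogonal projections. Sample one of them, $\Pi$, and query a basis of its range. Overall, $\langle W,\Pi\rangle\le k\gamma$ with probability at least $1/4$.

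In that event, the $k$ smallest eigenvalues of $Q^\top WQ$ have mean at most $\gamma$. The function $\lambda\mapsto\log(1+\gamma/\lambda)$ is convex and decreasing, so the log-determinant is at least $k\log2$. Lemma 10 gives $(q+k)\sqrt{2\gamma}\ge(k\log2)/4$. ∎

**Proof of Theorem 3(a) and (b).** Take $\kappa=\lceil\varepsilon^{-2}\rceil$ and $n=\lceil100\kappa(\kappa+1)/\varepsilon\rceil$. The Schur complement of $W$ on its last $\kappa$ coordinates has expected trace $\kappa(\kappa+1)/n$. With probability at least $0.99$, this trace is at most $\varepsilon$.

Extend each vector on those coordinates so as to minimize $v^\top Wv$. The extensions form a $\kappa$-dimensional subspace on which $v^\top Wv\le\varepsilon|v|^2$. Its normalized projection shows that the optimum is at most $2\varepsilon$ for each of the three penalties.

A successful output therefore has $\langle W,X\rangle\le3\varepsilon$ and $\mathcal R(X)\le3\varepsilon$. In (a) this gives $\|X\|_F^2\le3\varepsilon$, since $\|X\|_F^2\le\|X\|$. In (b) it gives $\|X\|_F^2\le9\varepsilon^2$. Apply Lemma 11 with $\gamma=12\varepsilon$, and with $k=\lfloor1/(12\varepsilon)\rfloor$ or $k=\lfloor1/(36\varepsilon^2)\rfloor$, respectively. ∎

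**Proof of Theorem 3(c).** Choose a power of two $n$ with $n^{-4/5}\sqrt{\log n}=\Theta(\varepsilon)$. The real tensor products of Pauli matrices form an orthogonal basis of the symmetric matrices. Each has operator norm $1$ and Frobenius norm $\sqrt n$, and all except $I$ are traceless. Let the $A_i$ be the traceless ones and their negatives. Parseval's identity gives
$$\|X\|_F^2\le1/n+n\mathcal R(X)^2.$$

Put $\kappa=\lceil n^{3/5}\rceil$. Szarek [21] shows that for $\kappa\le n/2$, the $(\kappa+1)$st smallest singular value of an $n\times n$ matrix with independent $\mathcal N(0,1/n)$ entries is $O(\kappa/n)$, with probability $1-O(e^{-c\kappa^2})$. By interlacing, the $\kappa$ smallest eigenvalues of $W$ are then $O(n^{-4/5})$.

The projection $\Pi$ onto their eigenvectors is uniformly distributed. Each $\langle A_i,\Pi/\kappa\rangle$ is a centered $(2/\sqrt\kappa)$-Lipschitz function of a Haar rotation. Concentration on $SO(n)$ and a union bound give, with probability tending to one,
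$$\mathcal R(\Pi/\kappa)=O\Big(\sqrt{\log n/(\kappa n)}\Big)=O(\varepsilon).$$

A successful output thus has $\langle W,X\rangle=O(\varepsilon)$ and $\|X\|_F^2=O(n^{-3/5}\log n)$. Lemma 11 gives $q=\tilde\Omega(n)=\tilde\Omega(\varepsilon^{-5/4})$. ∎

**Theorem 1 is optimal.** Let $\Phi_0(X)=(\langle W,X\rangle I+X)/10$. Its block matrix can be taken to be $(W\otimes I+\mathrm{SWAP})/10$, which has norm at most $1$. The first problem of Theorem 3(a) is to minimize $10\lambda_{\max}(\Phi_0(X))$ over $\Delta_n$.

Let $(X^*,Y^*)$ be a saddle point of $\langle Y,\Phi_0(X)\rangle$ on $\Delta_n\times\Delta_n$, with value $v\in[0,1]$. Consider (SDP) with
$$C=-I/3,\qquad B=I/3,\qquad\Phi(X)=\big(\Phi_0(X)+2(\operatorname{tr}X)I\big)/3.$$
The pair $(X^*,Y^*)/(v+2)$ is feasible with equal objective values, so this SDP is normalized. An output as in Theorem 1 has $\operatorname{tr}\hat X\ge1/(v+2)-3\varepsilon$. Hence
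$$\lambda_{\max}\big(\Phi_0(\hat X/\operatorname{tr}\hat X)\big)\le\frac{1+3\varepsilon}{\operatorname{tr}\hat X}-2\le v+O(\varepsilon).$$
Each product can be simulated with at most one query to $W$. So any algorithm with the guarantee of Theorem 1 needs $\Omega(\varepsilon^{-3/2})$ products.
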